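\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\scal}{\operatorname{R}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Mp}{\mathcal{M}^{+}}
\allowdisplaybreaks

\title[The Bartnik mass of arbitrary apparent horizons]{The Bartnik mass of apparent horizons of arbitrary dimension, topology, and number of components}
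\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mantoulidis and Schoen, and Chau and Martens in the degenerate case, showed that the Bartnik mass of a connected apparent horizon in a $3$-manifold equals the lower bound in the Riemannian Penrose Inequality. This has since been extended to $3$-spheres and to special metrics on higher dimensional spheres.

We prove it for every apparent horizon, with no restriction on the dimension, the topology, the metric, or the number of components. In particular, any finite family of $2$-spheres with $\lambda_1(-\triangle+K)\geq0$ is the outermost horizon of asymptotically Euclidean $3$-manifolds of non-negative scalar curvature whose mass is arbitrarily close to the Penrose bound for the total area. Thus Bray's inequality for several black holes is sharp whatever their individual areas are, and we show that it remains so in vacuum. The main new tool is an explicit model in which two horizons merge through mean convex surfaces with arbitrarily small gain of area.
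\end{abstract}

\maketitle

\section{Introduction and Results}
Let $(M,\gamma)$ be an asymptotically Euclidean manifold of dimension $n+1\geq3$ with non-negative scalar curvature. Suppose that its boundary $\Sigma$ is an outermost apparent horizon, in the sense that $\Sigma$ is minimal and $M$ contains no other compact minimal hypersurface. We call such manifolds \emph{admissible}, see Definition~\ref{def:adm}. The Riemannian Penrose Inequality bounds their ADM mass by
\begin{align}\label{eq:RPI}
m\geq m_o:=\frac12\left(\frac{\abs{\Sigma}}{\omega_n}\right)^{\frac{n-1}{n}},
\end{align}
where $\omega_n$ is the volume of the unit sphere $(\Sph^n,g_*)$. For $n=2$, it is due to Huisken and Ilmanen~\cite{HI} if $\Sigma$ is connected and to Bray~\cite{Bray} in general. It was proven for $n\leq 6$ by Bray and Lee~\cite{BL} and recently for all $n$ by Bi and Zhu~\cite{BZ}.

Only the total volume of the horizon enters~\eqref{eq:RPI}. Could a better bound hold once we know that there are two black holes of equal size, or that the horizon is a ring, or that its metric is complicated? The best possible bound for a given closed Riemannian manifold $(\Sigma,g)$ is by definition its \emph{Bartnik mass} $\mathcal{B}(\Sigma,g)$, the infimum of the masses of all admissible manifolds with boundary $(\Sigma,g)$, see~\cite{Bartnik,LM}.

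Mantoulidis and Schoen~\cite{MS} proved that $\mathcal{B}(\Sph^2,g)=m_o$ if $\lambda_1(-\triangle_g+K(g))>0$, and Chau and Martens~\cite{CM} added the case $\lambda_1=0$. Their method turns a path of metrics from $g$ to a round metric into a collar of almost constant area. It was carried over to certain metrics on $\Sph^n$ by Cabrera~Pacheco and Miao~\cite{CPM}. Cabrera~Pacheco, Cederbaum, Gehring, and Pe\~nuela~Diaz~\cite{CCGP}, whose work is our starting point, treated further classes of metrics, such as conformally round and $1/4$-pinched ones, and included an electric charge and a cosmological constant. Li and Mantoulidis~\cite{LM} settled all horizon metrics on $\Sph^3$.

Since they need a path to the round metric, all these results concern a single sphere. Li and Mantoulidis~\cite[Section~1.4]{LM} list the cases in which the Bartnik mass is unknown: disconnected horizons of dimension $2$ or $3$, connected $3$-dimensional horizons other than $\Sph^3$, and all higher dimensional horizons apart from the special spheres above. They compute Bray's outward minimizing relaxation of the mass in great generality. However, their extensions hide $\Sigma$ behind another horizon and are not admissible.

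Our main result covers all of these cases.

\begin{theorem*}[Existence of Extensions]
Let $n\geq2$ and $k\geq1$, let $M_1,\dots,M_k$ be admissible manifolds of dimension $n+1$, and let $(\Sigma,g)$ be the disjoint union of their boundaries. Then for every $m>m_o$, there is a (connected) admissible manifold with boundary $(\Sigma,g)$ which is isometric to $M_1\sqcup\dots\sqcup M_k$ near the boundary and to the end of the spatial Schwarzschild manifold of mass $m$ outside a compact set.
\end{theorem*}

\begin{theorem*}[Bartnik Mass of Apparent Horizons]
Let $(\Sigma,g)$ be a closed Riemannian manifold of dimension $n\geq2$, not necessarily connected. If it is the boundary of some admissible manifold, then $\mathcal{B}(\Sigma,g)=m_o$. For $n=2$, this is the case if and only if every component $\Sigma_i$ is a sphere with $\lambda_1(-\triangle_g+K(g))\geq0$, and then
\begin{align*}
\mathcal{B}(\Sigma_1\sqcup\dots\sqcup\Sigma_k,g)=\sqrt{\frac{\abs{\Sigma_1}+\dots+\abs{\Sigma_k}}{16\pi}}.
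\end{align*}
\end{theorem*}

We also show that, for any number of black holes of any given sizes, \eqref{eq:RPI} is sharp among scalar-flat manifolds (Theorem~\ref{thm:vacuum}). For $n\geq3$, we do not determine which $(\Sigma,g)$ bound an admissible manifold in the first place.

The proof replaces paths of metrics by cobordisms of positive scalar curvature which are swept out by mean convex level sets. It has three steps. First, we show that every admissible manifold yields such a cobordism from its boundary to a large round sphere. Second, we construct a cobordism from two spheres to one along which the volume hardly grows. This is the essential step for $n=2$. In this dimension, joining two round spheres by a thin neck destroys the condition $\lambda_1(-\triangle+K)\geq0$ on which collars depend. We therefore deform both spheres into long needles and join them at their tips, using a modified slice of Witten's Kaluza--Klein bubble~\cite{Witten}. Third, for $n\geq3$, we attach one and the same very long tube to all level sets of a cobordism, which makes the relative growth of their volume as small as we like.

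Section~\ref{sec:prelims} relates admissibility to mean convex functions. Section~\ref{sec:collar} treats collars and contains the first step. The other two steps and the gluing to a Schwarzschild end are in Section~\ref{sec:gluing}. We assemble the extensions in Section~\ref{sec:main} and compute the Bartnik mass in Section~\ref{sec:Bartnik}.

\section{Preliminaries}\label{sec:prelims}
Throughout, $n\geq2$, and closed manifolds may be disconnected. The mean curvature $H$ is the divergence of the unit normal, and level sets of a function are co-oriented by its gradient.

\subsection{Admissible Manifolds}
By a \emph{minimal hypersurface} we mean the compact support of a stationary integral varifold of codimension one which is smoothly embedded outside a closed set of Hausdorff dimension at most $n-7$. For $n\leq6$, this is a smooth closed embedded minimal hypersurface, possibly one-sided. In a manifold with boundary, stationarity refers to any smooth extension of the metric across the boundary.

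\begin{definition}[Admissible Manifolds]\label{def:adm}
A connected, complete, one-ended asymptotically Euclidean manifold $(M^{n+1},\gamma)$ with non-empty compact boundary is \emph{admissible} if $\scal(\gamma)\geq0$, if $\partial M$ is minimal, and if every minimal hypersurface in $M$ is contained in $\partial M$.
\end{definition}

This is the class used in~\cite{LM}, where for $n\geq7$ we understand that singular minimal hypersurfaces are excluded as well. We will use two known results.

\begin{theorem}[Strong Maximum Principle, {\cite{SW}, \cite[Theorem~4]{WhiteMP}}]\label{thm:SMP}
Let $S$ be a smooth connected boundary component of a domain $\Omega$, with $H\geq0$ for the outward normal. If a minimal hypersurface contained in $\overline\Omega$ meets $S$, then $H\equiv0$ on $S$.
\end{theorem}

A \emph{weak set flow} is a closed subset of space-time which stays disjoint from every smooth compact mean curvature flow from which it is disjoint at the start of that flow. The \emph{level set flow} $\{X_t\}_{t\geq0}$ of a compact set $X$ contains all weak set flows starting in $X$, see~\cite{Ilmanen,White}.

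\begin{theorem}[Limits of Mean Convex Flows, {\cite[Theorem~11.1]{White}}]\label{thm:White}
Let $X$ be a compact domain with smooth, strictly mean convex boundary in a closed Riemannian manifold. Then $X_\infty=\bigcap_{t\geq0}X_t$ lies in the interior of $X$, and $\partial X_\infty$ is empty or a minimal hypersurface.
\end{theorem}

\subsection{Mean Convex Functions}
\begin{definition}[Mean Convex Functions]
A smooth function $f$ on $(M^{n+1},\gamma)$ is \emph{$n$-convex} at $x$ if $\tr_P\nabla^2f>0$ for all hyperplanes $P\subset T_xM$. It is \emph{strictly mean convex} at $x$ if this holds for all hyperplanes $P\subset\ker df_x$. It is \emph{mean convex} if it is strictly mean convex at its critical points and its level sets have $H\geq0$ elsewhere.
\end{definition}

At a regular point, $\tr_{\ker df}\nabla^2f=\abs{\nabla f}H$. If $f$ is strictly mean convex on a compact set, then $e^{Cf}$ is $n$-convex there for large $C$. An $n$-convex function has $\triangle f>0$, and its Hessian has at least two positive eigenvalues. Sums and regularized maxima of $n$-convex functions are $n$-convex. We write $\Theta_c$ for a smooth convex function with $\Theta_c=0$ on $(-\infty,c]$ and $\Theta_c'>0$ on $(c,\infty)$. If $f$ is $n$-convex, then so is $\Theta_c(f)$ on $\{f>c\}$. Finally, for $\widetilde\gamma=e^{2\omega}\gamma$ and $P\subset\ker df$,
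\begin{align}\label{eq:confH}
\widetilde{\tr}_P\widetilde\nabla^2f=e^{-2\omega}\left(\tr_P\nabla^2f+n\langle\nabla\omega,\nabla f\rangle\right).
\end{align}

\begin{lemma}[Excluding Minimal Hypersurfaces]\label{lem:exclude}
Let $f\colon M\to[0,\infty)$ be a proper Morse function with regular level set $\partial M=\{f=0\}$ which is strictly mean convex on $\{f>0\}$. Then every minimal hypersurface lies in $\partial M$, and $\partial M$ is strictly outward minimizing.
\end{lemma}
\begin{proof}
Suppose that $f$ has a maximum $c>0$ on a minimal hypersurface. Choose $C$ such that $e^{Cf}$ is $n$-convex on $\{c/2\leq f\leq c\}$. The gradient of $\Theta_{e^{Cc/2}}(e^{Cf})$ has non-negative tangential divergence on the hypersurface, and positive divergence near the maximum. This contradicts stationarity. The second claim follows as in~\cite{CCGP} from the Divergence Theorem for $\nabla f/\abs{\nabla f}$. The isolated critical points do not contribute because this field is bounded.
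\end{proof}

We also need a converse. It is in the spirit of work of Gromov~\cite{Gromov} and of the notion of core of Harvey and Lawson~\cite{HL}. We include a proof for our setting.

\begin{lemma}[Existence of $n$-Convex Functions]\label{lem:psi}
Let $(W,\gamma)$ be compact and connected with $\partial W=\Sigma\sqcup S$, where $\Sigma\neq\emptyset$ is minimal and $S\cong\Sph^n$ has $H>0$ for the outward normal. Assume that every minimal hypersurface in $W$ lies in $\Sigma$. Then there is a smooth function $\psi$ on $W$ which vanishes on $\Sigma$ and is positive and $n$-convex on $W\setminus\Sigma$.
\end{lemma}
\begin{proof}
As $\Sigma$ is cobordant to a sphere, it bounds a compact manifold $N$. Extend $\gamma$ smoothly to $X=N\cup_\Sigma W$ and further to a closed manifold. Let $\mathcal{P}$ be the set of smooth functions $\psi\geq0$ on $X$ which vanish on $N$, are positive on $S$, and are $n$-convex wherever they are positive. It contains a function of the distance to $S$, and it is closed under countable sums with rapidly decreasing positive coefficients. Hence some $\psi\in\mathcal{P}$ has a zero set $Z$ which is contained in the zero set of every member of $\mathcal{P}$. We have to show that $Z=N$. We claim:
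\begin{itemize}
\item[$(*)$] If $\phi$ is smooth and $\phi\vert_Z$ has a local maximum at $x$, then $\phi$ is not strictly mean convex at $x$.
\end{itemize}
Suppose otherwise. Passing to $e^{C\phi}$ and subtracting a constant and a small multiple of $\dist(x,\cdot)^2$, we may assume that $\phi$ is $n$-convex on a small closed ball $B$ around $x$, that $\phi(x)=0$, and that $\phi<0$ on $(Z\cap B)\setminus\{x\}$. This is impossible if $x$ lies in the interior of $N$ or on the minimal hypersurface $\Sigma\subset Z$, so we may take $B$ in the interior of $W$. Let $\zeta$ be a cut-off function supported in $B$ and equal to $1$ near $x$. Choose $c<0$ such that $\phi<c$ on the intersection of $Z\cap B$ with the closure of $\{\zeta\neq1\}$. Within this closure, $\zeta\,\Theta_c(\phi)$ is supported in a compact subset of $\{\psi>0\}$. Therefore $C\psi+\zeta\,\Theta_c(\phi)\in\mathcal{P}$ for large $C$. This function is positive at $x$, a contradiction which proves~$(*)$.

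Next, $Z\times[0,\infty)$ is a weak set flow. Indeed, let $Y_t$ be a smooth compact mean curvature flow at small distance $d(t)>0$ from $Z$, and let $x\in Z$ be any nearest point. By $(*)$ for $\phi=-\dist(\cdot,Y_t)$, the parallel hypersurface through $x$ has $H\geq0$ at $x$ for the normal pointing away from $Y_t$. Hence $Y_t$ has $H\geq-Cd$ at the foot point and moves towards $x$ with speed at most $Cd$. So $d'\geq-Cd$ almost everywhere, and $d$ stays positive.

It follows that $N\subset Z\subset X_\infty$. By Theorem~\ref{thm:White} and our assumption, $\partial X_\infty\subset\Sigma$. The set $W\setminus\Sigma$ is connected and not contained in $X_\infty$, so it is disjoint from $X_\infty$.
\end{proof}

\subsection{Isotopies of Horizon Metrics}
For a metric $g$ and a function $u>0$ on a closed $n$-manifold, set
\begin{align*}
Q(g,u):=\scal(g)-\frac{2\triangle_gu}{u}.
\end{align*}
This is the scalar curvature of $u^2dt^2+g$. We write $g\in\Mp$ if $Q(g,u)>0$ for some $u$, or equivalently if $\lambda_1(-\triangle_g+\frac12\scal(g))>0$. Two metrics are \emph{isotopic} if, up to a diffeomorphism, they are joined by a smooth path in $\Mp$.

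\begin{lemma}[Conformal Isotopies]\label{lem:iso}\leavevmode
\begin{enumerate}
\item Every $g\in\Mp$ is isotopic to a metric of positive scalar curvature.
\item Conformal metrics of positive scalar curvature are isotopic. In particular, a metric of positive scalar curvature on $\Sph^n$ is isotopic to $g_*$ if $n=2$ or if it is rotationally symmetric.
\item Let $n\geq3$ and let $\{\widehat g^{\lambda}\}_{\lambda\in[0,1]}$ be a smooth path of metrics on a closed manifold. Suppose that, outside a finite set, each $\widehat g^\lambda$ is conformal to a metric of positive scalar curvature. Then any two metrics of positive scalar curvature in the conformal classes $[\widehat g^{0}]$ and $[\widehat g^{1}]$ are isotopic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Q(g,u)>0$ and $g_t=u^{2t/(n-1)}g$ for $t\in[0,1]$. A computation gives
\begin{align*}
u^{\frac{2t}{n-1}}Q(g_t,u^{1-t})=Q(g,u)+\frac{n\,t(2-t)}{n-1}\abs{\nabla\log u}_g^2>0,
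\end{align*}
and $Q(g_1,1)=\scal(g_1)$.

(2) Positivity of scalar curvature is a convex condition on $w$ for $e^{2w}g$ if $n=2$, and on $U$ for $U^{4/(n-2)}g$ if $n\geq3$. The metrics in question on $\Sph^n$ are conformally round.

(3) Let $L$ be the conformal Laplacian of $\widehat g^\lambda$. Outside the finite set, we have $LU=VU$ with $U,V>0$. Thus $\int\phi L\phi\geq\int V\phi^2$ for all $\phi$ supported away from that set. Since points have zero capacity, Fatou's Lemma extends this to all smooth $\phi$, so $\lambda_1(L)>0$. The first eigenfunctions on each component now give a path of metrics of positive scalar curvature in the classes $[\widehat g^\lambda]$, and we conclude by~(2).
\end{proof}

\section{Collar extensions}\label{sec:collar}
\subsection{Reparametrizing Collars}
Consider a collar $\gamma=v(t,\cdot)^2dt^2+g_t$ on $I\times\Sigma$. Its leaves have second fundamental form $\II=\frac{1}{2v}\partial_tg_t$ and mean curvature $H=\frac1v\partial_t\log\sqrt{\det g_t}$. The Gau{\ss} equation and the second variation formula give
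\begin{align}\label{eq:scal}
\scal(\gamma)=Q-\frac{2\,\partial_tH}{v}-H^2-\abs{\II}^2,\qquad Q=Q(g_t,v(t,\cdot)).
\end{align}
For a function $\sigma$ with values in $I$, let $\gamma_\sigma:=v(\sigma(t),\cdot)^2dt^2+g_{\sigma(t)}$. The leaves of $\gamma_\sigma$ have mean curvature $\sigma'H$, and \eqref{eq:scal} yields
\begin{align}\label{eq:repar}
\scal(\gamma_\sigma)=(1-\sigma'^2)\,Q+\sigma'^2\scal(\gamma)-\frac{2\sigma''H}{v},
\end{align}
with the data of $\gamma$ evaluated at $\sigma(t)$. A collar is \emph{stationary} where $v$ and $g_t$ do not depend on $t$.

\begin{lemma}[Stopping and Starting]\label{lem:stop}\leavevmode
\begin{enumerate}
\item Suppose that $\scal(\gamma)\geq0$, $H>0$, and $Q>0$ for $t\in[b-\delta,b]$. Let $\sigma$ be smooth and concave with $\sigma(t)=t$ for $t\leq b-\delta$ and $\sigma(t)=b$ for large $t$. Then $\gamma_\sigma$ has mean convex leaves for $t\geq b-\delta$, is eventually stationary, and has $\scal(\gamma_\sigma)>0$ wherever $\sigma'<1$.
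\item Let $\sigma$ be smooth on $[0,b)$ with $\sigma'(0)=0<\sigma''(0)$. For small $\delta>0$, there is a smooth function $\widetilde\sigma$ equal to $\sigma(0)$ for $t\leq-\delta$ and to $\sigma$ for $t\geq\delta$ such that $0\leq\widetilde\sigma''\leq\sigma''(0)+o(1)$ on $[-\delta,\delta]$ as $\delta\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is immediate from~\eqref{eq:repar}. For (2), extend $\sigma$ by a constant to $t<0$, mollify at a scale much smaller than $\delta$, and interpolate back to $\sigma$ on $[\delta/2,\delta]$. On this interval $\sigma''>0$ and the mollifications converge in $C^2$.
\end{proof}

The next lemma is a form of the collar of Mantoulidis and Schoen~\cite{MS}, see also~\cite{CPM,CCGP,LM}.

\begin{lemma}[Collar Extension]\label{lem:collar}
Let $g_0$ and $g_1$ be isotopic metrics on a closed connected manifold $\Sigma$ with $\abs{\Sigma}_{g_0}\leq\abs{\Sigma}_{g_1}$, and let $Q(g_j,u_j)>0$ for $j=0,1$. Then there is a compact collar with $\scal>0$ and $H\geq0$ which begins with $u_0^2dt^2+g_0$ and, up to a diffeomorphism of $\Sigma$, ends with $u_1^2dt^2+g_1$.
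\end{lemma}
\begin{proof}
Choose a path $\{g_t\}_{t\in[0,1]}$ in $\Mp$ which is constant near both ends, and scale it so that its volume $V(t)$ is non-decreasing. The condition $Q(g,u)>0$ is convex in $u$ and open in $g$. Hence a partition of unity in $t$ gives functions $u_t$ with $Q(g_t,u_t)>0$ which equal $u_0$ and $u_1$ near the ends. Solve $\triangle_{g_t}\zeta_t=V'/V-\frac12\tr_{g_t}\partial_tg_t$ and pull back $g_t$ and $u_t$ by the flow of $\nabla\zeta_t$. Then $u_t^2dt^2+g_t$ has $H=V'/(Vu_t)\geq0$. Now apply~\eqref{eq:repar} with $\sigma(t)=t/T$ and $T$ large.
\end{proof}

\subsection{Monotone Cobordisms}
The following notion is modeled on the monotone collars of~\cite{LM} but allows the topology of the leaves to change.

\begin{definition}[Monotone Cobordisms, Initial Collars]
A \emph{monotone cobordism} from $(\Sigma_-,g_-)$ to $(\Sigma_+,g_+)$ is a compact manifold $(W,\gamma)$ with $\scal(\gamma)>0$ and $\partial W=\Sigma_-\sqcup\Sigma_+$, together with a mean convex Morse function $f\colon W\to[0,T]$, such that $\Sigma_-=\{f=0\}$, $\Sigma_+=\{f=T\}$, and $\gamma=df^2+g_\pm$ near $\Sigma_\pm$.

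An \emph{initial collar} ending in $(\Sigma,g_-)$ is a collar on $[0,T]\times\Sigma$ with $\scal\geq0$ and $H\geq0$ which equals $dt^2+g_-$ near $t=T$ and has the following property: for some $t_1\in(0,T)$, we have $H=0$ at $t=0$, $H>0$ on $(0,t_1]$, and $\scal>0$ on $[t_1,T]$.
\end{definition}

Monotone cobordisms can be composed and rescaled. After lengthening them by products, we can also take disjoint unions. At each critical point of $f$, the Hessian has at least two positive eigenvalues. So $W$ is built from a collar of $\Sigma_+$ by attaching handles of index at least $2$. In particular, if $\Sigma_+$ is a sphere, then $W$ is simply connected and $\Sigma_-$ is orientable.

We now cut an admissible manifold into an initial collar and a monotone cobordism. Note that $\Sigma$ may be degenerate and that $\scal(\gamma)$ may vanish identically.

\begin{proposition}[Cutting Near the Horizon]\label{prop:cut}
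Let $(W,\gamma)$ be as in Lemma~\ref{lem:psi}, assume that $\scal(\gamma)\geq0$ and $\gamma\vert_S\in\Mp$, and let $\varepsilon>0$. Then there are an initial collar, isometric to $W$ near $\Sigma$ and ending in some $(\Sigma,g_-)$, and a monotone cobordism from $(\Sigma,g_-)$ to some $(S,g_+)$, such that
\begin{enumerate}
\item $\abs{\Sigma_i}_\gamma\leq\abs{\Sigma_i}_{g_-}\leq\abs{\Sigma_i}_\gamma+\varepsilon$ for each component $\Sigma_i$ of $\Sigma$, and $\abs{S}_{g_+}\leq\abs{S}_\gamma$,
\item $g_+$ is isotopic to $\gamma\vert_S$, and $g_-$ is isotopic to $\gamma\vert_\Sigma$ if $\gamma\vert_\Sigma\in\Mp$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: A foliation near $\Sigma$.} Let $\psi$ be given by Lemma~\ref{lem:psi}. The normal graph $Y$ of a small positive function over $\Sigma_i$ cannot have $H\leq0$ everywhere. Otherwise, the maximum of $\psi$ over the slab between $\Sigma_i$ and $Y$ would lie on $Y$, and there
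\begin{align*}
0\geq\triangle_Y\psi=\tr_{TY}\nabla^2\psi-H\partial_\nu\psi>0.
\end{align*}
In particular, the Jacobi operator $J$ of $\Sigma_i$ has first eigenvalue $\mu\geq0$. Let $\phi>0$ be a first eigenfunction.

As in~\cite{Galloway}, consider the map $(w,c)\mapsto(H(\operatorname{graph}w)-c,\int w\phi)$. Its linearization $(Jw-c,\int w\phi)$ at $0$ has index zero. It is injective, since testing $Jw=c$ against $\phi$ gives $c=0$ if $\int w\phi=0$, and then $w=0$. So the preimages of $(0,\tau)$ are graphs of constant mean curvature. Their initial velocity is a positive multiple of $\phi$ if $\mu=0$ and of $J^{-1}1>0$ if $\mu>0$. Thus $\gamma=v^2d\tau^2+g_\tau$ on a collar $\{0\leq\tau\leq\tau_*\}$ of $\Sigma$, and on each component of this collar $H=H(\tau)$, with $H(\tau)>0$ for $\tau>0$. We write $\{\tau\geq b\}$ for the complement of $\{\tau<b\}$ in $W$.

\emph{Step 2: A function adapted to both boundaries.} Choose $c>0$ with $\psi>2c$ on $\{\tau\geq\tau_*\}$, and then $\tau_1<\min\{1,\tau_*/4\}$ with $\psi<c/2$ on $\{\tau\leq4\tau_1\}$. Take $C$ so large that $e^{C\tau}$ is $n$-convex for $\tau_1\leq\tau\leq\tau_*$. Let $f$ be a regularized maximum of $\psi$ and $c+\frac c2e^{C(\tau-\tau_*)}$ on the collar, and $f=\psi$ elsewhere. Then $f$ is $n$-convex on $\{\tau\geq\tau_1\}$. On $\{\tau\leq4\tau_1\}$, which is one of its sublevel sets, it is an increasing function of $\tau$.

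Next, pick $u$ with $Q(\gamma\vert_S,u)>0$, extend it to a neighborhood of $S$, and set $s=-\dist(\cdot,S)/u$. On a thin collar $\{-s_*\leq s\leq0\}$, the level sets of $s$ have $H>0$ and $Q>0$. There, we replace $f$ by a regularized maximum of $f$ and $C'(e^{Cs}-e^{-Cs_*/2})$, with $C$ and then $C'$ large. Now $f$ is also an increasing function of $s$ near $S$ and is maximal exactly on $S$.

\emph{Step 3: Starting from rest.} Let $0<\tau_0<\tau_1$. We work on each component of the collar separately. By Sard's Theorem, $H$ has a regular value $h$ with $0<h<\tau_0\min_{[\tau_0,3\tau_1]}H$. Let $\tau_h$ be the largest $\tau<\tau_0$ with $H(\tau)=h$. Then $H'(\tau_h)>0$, and $H>h$ on $(\tau_h,3\tau_1]$. Fix a cut-off function $\xi$ with $\xi=1$ for $\tau\leq2\tau_1$ and $\xi=0$ for $\tau\geq3\tau_1$, set $y=1-\xi h^2/H^2$, and solve
\begin{align*}
\sigma''=\tfrac12y'(\sigma),\qquad\sigma(0)=\tau_h,\quad\sigma'(0)=0.
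\end{align*}
Then $\sigma''(0)>0$ and $\sigma'^2=y(\sigma)$. So $\sigma$ increases and reaches $3\tau_1$ in finite time, after which $\gamma_\sigma$ coincides with $\gamma$ and extends over the rest of $W$. Where $\xi=1$, we have $\sigma''H=(1-y)H'$, so \eqref{eq:scal} and~\eqref{eq:repar} give
\begin{align*}
\scal(\gamma_\sigma)=\scal(\gamma)+(1-y)\left(H^2+\abs{\II}^2\right)>0.
\end{align*}
At $t=0$, this says that $Q>2\sigma''(0)H/v>0$ on the leaf $\tau=\tau_h$. By Lemma~\ref{lem:stop}(2) and~\eqref{eq:repar}, we can therefore modify $\sigma$ near $t=0$, keeping $\scal>0$ and $H\geq0$, so that $\gamma_\sigma$ begins with the stationary collar
\begin{align}\label{eq:stat}
v(\tau_h,\cdot)^2dt^2+g_{\tau_h}.
\end{align}

\emph{Step 4: Positive scalar curvature.} Let $c_1$ be the value of $f$ at $\tau=\tau_1$, and let $U=1-\eta\,\Theta_{c_1}(f)$. Fix $\eta>0$ so small that, for the metric $U^{4/(n-1)}\gamma$, the function $f$ is still $n$-convex on $\{\tau\geq\tau_1\}$ and $Q>0$ still holds near $S$. The scalar curvature of $U^{4/(n-1)}\gamma_\sigma$ has the sign of
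\begin{align*}
\scal(\gamma_\sigma)\,U+\tfrac{4n}{n-1}\,\eta\,\triangle_{\gamma_\sigma}\Theta_{c_1}(f).
\end{align*}
As $\tau_0\to0$, the metric $\gamma_\sigma=y^{-1}v^2d\tau^2+g_\tau$ converges smoothly to $\gamma$ on $\{\tau\geq\tau_1\}$. So for small $\tau_0$, the second term is non-negative, and it has a positive lower bound independent of $\tau_0$ on $\{\tau\geq2\tau_1\}$. The first term is positive on $\{\tau\leq2\tau_1\}$ and at least $-o(1)$ elsewhere. Thus the scalar curvature is positive for small $\tau_0$, and $f$ remains $n$-convex on $\{\tau\geq\tau_1\}$.

\emph{Step 5: Conclusion.} Make the new metric stationary at $S$ by Lemma~\ref{lem:stop}(1). By Lemmas~\ref{lem:iso}(1) and~\ref{lem:collar}, we can attach collars of constant volume to both stationary ends so that the ends become products over metrics $g_\pm$. On the collars, continue $f$ as a suitable increasing function of the collar coordinate. The critical set of $f$ is a compact subset of the region where $f$ is $n$-convex, so a small perturbation there makes $f$ a Morse function. This is the monotone cobordism.

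For the initial collar, take the original metric $\gamma$ on $\{\tau\leq\tau_h\}$. Since $Q>0$ at $\tau_h$, we can stop it at~\eqref{eq:stat} by Lemma~\ref{lem:stop}(1) and continue to $dt^2+g_-$ by Lemma~\ref{lem:collar}. Any time at which $0<\sigma'<1$ serves as $t_1$, and we reparametrize so that $t_1$ and $T$ are the same for all components. Claims (1) and (2) hold for small $\tau_0$, because the volume of $g_\tau$ increases with $\tau$, $g_{\tau_h}\to\gamma\vert_\Sigma$ smoothly, and $U\leq 1$ is constant on $S$.
\end{proof}

\section{Gluing methods}\label{sec:gluing}
\subsection{Merging Two Horizons}
\begin{proposition}[Merging]\label{prop:merge}
Let $n\geq2$ and $A_1,A_2,\varepsilon>0$. There is a monotone cobordism from the disjoint union of two round $n$-spheres of volumes $A_1$ and $A_2$ to a round $n$-sphere of volume at most $A_1+A_2+\varepsilon$.
\end{proposition}

We will start from a stationary collar over a long thin sphere and alter it near one cross section of its bottom leaf, so that this leaf splits in two. We need the following formula. For a metric $d\rho^2+a(\rho)^2d\theta^2$, the Hessian of $y=F(\rho)\sin\theta$ in the orthonormal frame $(\partial_\rho,a^{-1}\partial_\theta)$ is
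\begin{align*}
\begin{pmatrix}F''\sin\theta&(F/a)'\cos\theta\\(F/a)'\cos\theta&(a'F'/a-F/a^2)\sin\theta\end{pmatrix}.
\end{align*}
Let $F,F'>0$, and evaluate this on the tangent vector $(a^{-1}F\cos\theta,-F'\sin\theta)$ of the level curves. We find that the level sets of $y$ in $d\rho^2+a^2d\theta^2+w(\rho)^2g_{\Sph^{n-1}}$ satisfy
\begin{align}\label{eq:Hy}
\frac{\abs{\nabla y}^3H}{\sin\theta}=\frac{F^2F'}{a^2}\left(\log\frac{a^2w^{n-1}F'}{F^2}\right)'\cos^2\theta+F'^3\left(\frac{a'}{a}+(n-1)\frac{w'}{w}-\frac{F}{a^2F'}\right)\sin^2\theta.
\end{align}
For constant $w$, this gives the geodesic curvature of the level curves.

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
Choose $z_1,z_2\in(0,\pi/4]$ with $z_1/z_2=A_1/A_2$, and set $r_0=\frac14\min\{z_1,z_2\}$. Let $\chi\colon[0,\infty)\to[0,1]$ be smooth and non-increasing, equal to $1$ near $0$, and positive exactly on $[0,r_0)$. For small $\delta>0$, we will construct a compact connected manifold $(W,\gamma)$ with $\scal(\gamma)>0$ and the following properties.
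\begin{enumerate}[label=(\alph*)]
\item $\partial W$ consists of two totally geodesic spheres $\Sigma_1,\Sigma_2$ and a sphere $S$ with $\gamma\vert_S\in\Mp$. If $n\geq3$, all three are rotationally symmetric with positive scalar curvature.
\item $\abs{\Sigma_i}/\abs{S}\to z_i/(z_1+z_2)$ as $\delta\to0$.
\item There is a continuous function $y\geq0$ on $W$ which is maximal exactly on $S$ and whose zero set consists of $\Sigma_1$, $\Sigma_2$, and an arc. Elsewhere $y$ is smooth without critical points, and its level sets are connected with $H\geq0$. For some $y_0>0$, none of the levels in $(0,y_0)$ is minimal.
\end{enumerate}

\emph{Case $n=2$.} On $[-z_1,z_2]\times[0,1]$, consider the metric $dz^2+\cos^2\!z\,dt^2$ of curvature $1$. Let $(\rho,\theta)$, $\theta\in[0,\pi]$, be its polar coordinates around $(z,t)=(0,0)$, and let $a=\sin\rho$. The metric then reads $(1-a^2)^{-1}da^2+a^2d\theta^2$, and $\tan t=\tan\rho\,\sin\theta$. On the half disc $\{a<r_0\}$, we replace it by
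\begin{align*}
h=\frac{da^2}{p(a)}+a^2d\theta^2,\qquad p(a)=1-a^2+\frac{\delta^2\chi(a)}{a^2},
\end{align*}
and we set
\begin{align*}
\gamma=e^{-2U}h+e^{2U}d\varphi^2,\qquad U(a)=-\int_a^{r_0}\frac{\delta\,\chi(s)(1-s^2)}{s^2\sqrt{p(s)}}\,ds.
\end{align*}
Here $\varphi$ has period $2\pi\kappa$, with $\kappa$ to be determined. Outside the half disc, this continues smoothly as $\gamma=\cos^2\!z\,dt^2+dz^2+d\varphi^2$.

For metrics of this form, which go back to Brill~\cite{Brill}, $\scal(\gamma)=2e^{2U}(K(h)-\abs{\nabla U}_h^2)$. We have
\begin{align*}
K(h)=-\frac{1}{2a}\frac{dp}{da}=1+\frac{\delta^2\chi}{a^4}-\frac{\delta^2}{2a^3}\frac{d\chi}{da},\qquad\abs{\nabla U}^2_h=\frac{\delta^2\chi^2(1-a^2)^2}{a^4},
\end{align*}
and therefore
\begin{align}\label{eq:Rbubble}
\scal(\gamma)\geq2e^{2U}\left(1+\frac{\delta^2\chi}{a^2}\right).
\end{align}

Near $a=0$, we have $\frac{dU}{da}=\frac{\delta(1-a^2)}{a\sqrt{\delta^2+a^2-a^4}}$. Hence $e^U=a\,c$, where $c$ is a smooth positive function of $a^2$, and
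\begin{align*}
\gamma=\frac{da^2}{c^2(\delta^2+a^2-a^4)}+c^2a^2d\varphi^2+\frac{d\theta^2}{c^2}.
\end{align*}
With $\kappa:=1/(\delta\,c(0)^2)$, this is a smooth metric on the product of a disc, with polar coordinates $(a,\varphi/\kappa)$, and the interval $\{0\leq\theta\leq\pi\}$. So the circle over the origin has been replaced by an arc which joins two disjoint boundary pieces $\{\theta=0\}$ and $\{\theta=\pi\}$. By~\eqref{eq:Rbubble}, $\scal(\gamma)>0$ holds on the arc, too. Moreover, $s^2p(s)\geq\delta^2\chi+s^2/2$ gives
\begin{align*}
-U(a)\leq\int_a^\infty\frac{\delta\,ds}{s\sqrt{\delta^2+s^2/2}}=\operatorname{arsinh}\frac{\sqrt2\,\delta}{a}.
\end{align*}
Thus $c(0)^2\geq1/(8\delta^2)$, that is, $\kappa\leq8\delta$.

It remains to close up the sides $z=-z_1$ and $z=z_2$. Fix a smooth function $P_0$ on $[0,\infty)$ with $P_0(0)=0$, $P_0'(0)=2$, and $P_0=1$ on some interval $[C_0,\infty)$, such that $-P_0''$ is non-negative and non-increasing. Then $0\leq P_0'\leq C_0\abs{P_0''}$. Let $P(z)=P_0(\kappa^{-1}\min\{z+z_1,z_2-z\})$. For small $\delta$, this function equals $1$ on a neighborhood of the half disc. Outside the half disc, we redefine
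\begin{align*}
\gamma=\cos^2\!z\,dt^2+g_\kappa,\qquad g_\kappa=\frac{dz^2}{P}+P\,d\varphi^2.
\end{align*}
As $\abs{P'}=2/\kappa$ at both ends, $g_\kappa$ is a smooth metric on $\Sph^2$, on which $z$ is a smooth function. Since $\abs{\tan z}\leq1$ and $\abs{P'}\leq C_0\kappa\abs{P''}$, we obtain for small $\delta$
\begin{align*}
\scal(\gamma)=Q(g_\kappa,\cos z)=-P''+2P+2P'\tan z\geq\tfrac12\abs{P''}+2P>0.
\end{align*}

Let $S=\{t=1\}$. The rest of the boundary consists of two spheres. They are totally geodesic because $\gamma$ is locally invariant under reflection in $\theta$ or in $t$. This proves~(a). Away from the caps, the area of a $\varphi$-invariant surface is $2\pi\kappa$ times the $h$-length of its profile curve, and the area form of $g_\kappa$ is $dz\,d\varphi$. Hence
\begin{align*}
\abs{S}=2\pi\kappa(z_1+z_2),\qquad\abs{\Sigma_i}=2\pi\kappa\left(z_i-\arcsin r_0+\int_0^{r_0}\frac{da}{\sqrt{p(a)}}\right),
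\end{align*}
and (b) follows by dominated convergence. For the same reason, the mean curvature of a $\varphi$-invariant surface has the sign of the $h$-geodesic curvature of its profile curve.

For (c), let $\rho$ now be the radial arc length of $h$, normalized to equal $\arcsin a$ for $a\geq r_0$, and let a prime denote $\frac{d}{d\rho}$, so that $a'=\sqrt p$. Define $G$ by $G'=-a^{-2}$ and $G=\cot\rho$ for $a\geq r_0$. Then $G>0$, and $G\to\infty$ as $a\to0$. Set $F=1/G$ and $y=F\sin\theta$, and continue $y$ by $\tan t$ outside the half disc. This function has the required zero set, and its other level sets are regular spheres. Since $a^2F'=F^2$, formula~\eqref{eq:Hy} shows that its level curves have $h$-geodesic curvature
\begin{align*}
\frac{F'^3\sin^3\theta}{\abs{\nabla y}_h^3}\,D,\qquad D:=\frac{a'}{a}-G.
\end{align*}
We have $D=0$ for $a\geq r_0$, while for $a<r_0$
\begin{align*}
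D'=-K(h)+\frac{1-p}{a^2}\leq-\frac{2\delta^2\chi}{a^4}<0.
\end{align*}
So the level sets of $y$ have $H>0$ over the half disc. Outside of it, they are level sets of $t$ and have $H=0$. All small positive levels meet the half disc, which proves~(c).

\emph{Case $n\geq3$.} Start from $dz^2+dt^2+\delta^2g_{\Sph^{n-1}}$ over the same rectangle. Close up both sides with the product of $[0,1]$ and a rotationally symmetric cap of positive scalar curvature with cylindrical end, obtained by scaling a fixed cap by $\delta$. In Euclidean polar coordinates, replace the metric over the half disc $\{\rho<r_0\}$ by
\begin{align*}
\gamma=d\rho^2+a^2d\theta^2+w^2g_{\Sph^{n-1}},\qquad a^2=\rho^2+\delta^2\chi(\rho),\quad w=\frac{\delta\rho}{a}.
\end{align*}
Again, $\gamma$ is smooth along the arc $\{\rho=0\}$. Where $\chi=1$, we have $w'=\delta^3/a^3\leq1$ and
\begin{align*}
\scal(\gamma)=\frac{(4n-6)\delta^2}{a^4}+(n-1)(n-2)\frac{1-w'^2}{w^2}>0.
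\end{align*}
On the rest of the half disc, $\scal(\gamma)=(n-1)(n-2)\delta^{-2}+O(1)>0$. The same formulas, with $6n-6$ in place of $4n-6$, hold for the boundary metric $d\rho^2+w^2g_{\Sph^{n-1}}$. This gives~(a), and (b) holds because $w/\delta\to1$ boundedly for $\rho>0$. For (c), take $y=t=\rho\sin\theta$. The two brackets in~\eqref{eq:Hy} are then $(n-3)w'/w$ and $(n-2)w'/w+\delta^2\chi/(\rho a^2)$. Since $w'\geq0$, both are non-negative, and the second is positive on the half disc.

\emph{Conclusion.} Multiply $\gamma$ by $e^{2\eta\Theta_{y_0/2}(y)}$ with $\eta>0$ so small that $\scal>0$, (a), and (b) persist. By~\eqref{eq:confH}, $S$ is now strictly mean convex, and all positive levels of $y$ have $H\geq0$ and $H\not\equiv0$. By Theorem~\ref{thm:SMP}, $y$ cannot have a positive maximum on a minimal hypersurface. As an arc has vanishing $n$-dimensional measure, every minimal hypersurface lies in $\Sigma_1\cup\Sigma_2$.

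By (b), for small $\delta$ we can rescale so that $\abs{\Sigma_i}\geq A_i$ and $\abs{S}\leq A_1+A_2+\varepsilon$. Proposition~\ref{prop:cut} gives a monotone cobordism from $\Sigma_1\sqcup\Sigma_2$ to $S$ with the same volume bounds. Its boundary metrics are isotopic to round ones by Lemma~\ref{lem:iso}(2), and we attach collars from Lemma~\ref{lem:collar}.
\end{proof}

\begin{remark}[The Model for $n=2$]
Put $\chi=1$ and drop the terms $-a^2$ from $p$ and $-s^2$ from $U$. With $U$ normalized to vanish at infinity and $a^2=r(r-2\delta)$, the metric becomes $(1-\frac{2\delta}{r})^{-1}dr^2+(1-\frac{2\delta}{r})d\varphi^2+r^2d\theta^2$. This is a static slice of the doubly Wick rotated Schwarzschild solution, the four-dimensional version of the bubble in~\cite{Witten}. Far from the arc, it approaches the product of a half plane and a circle. This is why it fits into the collar of a thin sphere.
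\end{remark}

\subsection{Controlling the Volume for $n\geq3$}
The tubes in the next proof are a conformal version of the thin necks of Gromov and Lawson~\cite{GL} and Schoen and Yau~\cite{SY}. The point is to attach them to all level sets at once without losing mean convexity.

\begin{proposition}[Almost Constant Volume]\label{prop:tube}
Let $n\geq3$ and $\varepsilon>0$. If there is a monotone cobordism from $(\Sigma,g_-)$, $\Sigma\neq\emptyset$, to a round sphere, then there is also one from $(\Sigma,g_-)$ to a round sphere of volume at most $\abs{\Sigma}_{g_-}+\varepsilon$.
\end{proposition}
\begin{proof}
\emph{Step 1: Coordinates.} Let $(W,\gamma,f)$ be the given cobordism. Since $f$ is a Morse function without interior local maxima, almost every gradient line starting on $\Sigma$ reaches $\{f=T\}$. Choose one such line for each component $\Sigma_i$. We carry out the following construction in disjoint neighborhoods of these lines.

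The flow of $\nabla f/\abs{\nabla f}^2$ gives coordinates $(t,x)\in[0,T]\times B$, with $B\subset\R^n$ a ball around $0$, in which $f=t$ and $\gamma=v^2dt^2+g_t$. We regard $g_t(x)$ as a matrix. Its determinant is non-decreasing in $t$. On intervals around $0$ and $T$, we have $v=1$ and $\partial_tg_t=0$. So there is a smooth non-decreasing function $\sigma\colon[0,T]\to[0,T]$, constant near both ends, with $g_{\sigma(t)}=g_t$. Let $\abs{x}_\tau$ be the norm of $x$ with respect to $g_\tau(0)$, and choose $C_1$ such that $\rho_\tau(x):=e^{-C_1\tau}\abs{x}_\tau$ is non-increasing in $\tau$.

\emph{Step 2: The new metrics.} Let $\alpha=\frac{n-2}{2}$, and let $\zeta$ be a cut-off function supported in the interior of $B$ and equal to $1$ near $0$. Let $\beta_0\colon\R\to[0,1]$ be smooth with $\beta_0=0$ on $(-\infty,-2]$ and $\beta_0=1$ on $[-1,\infty)$. For large $L$, small $\delta$, and $\lambda\in[0,1]$, put
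\begin{align*}
\beta(x)=\beta_0\left(L^{-1}\log(\abs{x}/\delta)\right),\qquad b(x)=1-\lambda(1-\beta(x)),\qquad\tau=b(x)\sigma(t).
\end{align*}
On $[0,T]\times(B\setminus\{0\})$, define
\begin{align*}
\gamma^\lambda=v^{2\beta}dt^2+g^\lambda_t,\qquad g_t^\lambda=\left(\beta+\zeta\,\frac{\delta^\alpha}{\rho_\tau^\alpha}\right)^{2/\alpha}\widehat g^\lambda_t,\qquad\widehat g_t^\lambda(x)=g_\tau(b(x)x).
\end{align*}
The last expression means evaluation of the matrix, not a pull-back. These metrics equal $\gamma$ near $\partial B$ and are products near $t=0$ and $t=T$. We claim that $\scal(\gamma^\lambda)>0$ for all $\lambda$ if $L$ is large and $\delta$ is small. Below, $c,C>0$ do not depend on $L,\delta,\lambda$.

First, let $\abs{x}\leq\delta e^{-L}$. For constant $\tau$, the metric $k_\tau=\rho_\tau^{-2}g_\tau(0)$ on $\R^n\setminus\{0\}$ is a dilation invariant round cylinder of radius $e^{C_1\tau}$, so $\scal(k_\tau)\geq c$. Use $\log\abs{x}$ and $x/\abs{x}$ as coordinates. In them, the first and second derivatives of $\beta$ are $O(1/L)$, and $\rho_\tau/\delta=O(e^{-L})$. So on each cylindrical piece of unit length, $\delta^{-2}g_t^\lambda$ is $O(1/L)$-close in $C^2$ to one of the $k_\tau$, and $\log v^\beta$ is $O(1/L)$-close in $C^2$ to a constant. Fixing $L$ large, we obtain $Q(g_t^\lambda,v^\beta)\geq c\,\delta^{-2}$. The other terms in~\eqref{eq:scal} involve only $t$-derivatives and are bounded by $C$. Thus $\scal(\gamma^\lambda)>0$ for small $\delta$.

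Next, let $\delta e^{-L}\leq\abs{x}\leq r_1$, where $r_1$ is small and $\zeta=1$ on this set. Here $\beta=b=1$ and $g_t^\lambda=U^{2/\alpha}g_t$, with $U=1+w$ and $w=(\delta/\rho_{\sigma(t)})^\alpha$. We have
\begin{align*}
Q(U^{2/\alpha}g_t,v)=U^{-2/\alpha}\left(Q(g_t,v)-\frac{4(n-1)}{n-2}\frac{\triangle_{g_t}w}{U}-\frac{4\langle\nabla w,\nabla v\rangle}{Uv}\right).
\end{align*}
Moreover, $-\triangle_{g_t}w=\alpha^2w\abs{x}_t^{-2}+O(w/\abs{x})$ and $\abs{\nabla w}=O(w/\abs{x})$. The quantities $\partial_t\log U$, $\partial_t^2\log U$, and $1-U^{-2/\alpha}$ are all $O(w/U)$. Comparing~\eqref{eq:scal} for $\gamma^\lambda$ and for $\gamma$, and using $U^{1/\alpha}\abs{x}\leq C(r_1+\delta)$, we find
\begin{align*}
\scal(\gamma^\lambda)\geq\scal(\gamma)+\frac wU\left(\frac{c}{(r_1+\delta)^2}-C\right)>0
\end{align*}
once $r_1$ is fixed small enough and $\delta\leq r_1$.

Finally, on $\{\abs{x}\geq r_1\}$ we have $\gamma^\lambda\to\gamma$ smoothly as $\delta\to0$. This proves the claim. We now fix $L$ and $\delta$.

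\emph{Step 3: Closing the tubes.} Take $\lambda=1$. For fixed $x$, the point $b(x)x$ is fixed and $\tau$ is non-decreasing in $t$. Hence $\det g^1_t(x)$ is non-decreasing in $t$, and the leaves of $\gamma^1$ have $H\geq0$. Where $\beta=0$, we have $\gamma^1=dt^2+\delta^2k_0$, the product of $[0,T]$ and a round cylinder of radius $\delta$. Cut this cylinder along a cross section, insert a further piece of any length $\ell_i\geq0$, and close it with a rotationally symmetric cap of positive scalar curvature. Doing so independently of $t$, we obtain a monotone cobordism $W'$.

The capped cylinder is rotationally symmetric, so it can be written as a smooth conformal multiple of $g_0(0)$ on the ball which was cut off. Thus for $t\in\{0,T\}$, the boundary metric of $W'$ has positive scalar curvature and is conformal to $\widehat g_t^1$. The metrics $\widehat g_t^\lambda$ are smooth across $x=0$, and $\widehat g_t^0=g_t$. Away from $x=0$, they are conformal to $g_t^\lambda$, which has positive scalar curvature by Step~2. By Lemma~\ref{lem:iso}(3), the boundary metrics of $W'$ are isotopic to those of $W$.

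\emph{Step 4: Volumes.} The difference $D$ between the volumes of the top and the bottom of $W'$ does not depend on the lengths $\ell_i$. For any large $N$, we can choose the $\ell_i$ so that each $\Sigma_i$ has volume $N\abs{\Sigma_i}_{g_-}$. After rescaling, $\Sigma_i$ has volume $\abs{\Sigma_i}_{g_-}$ and the top has volume $\abs{\Sigma}_{g_-}+D/N$. Take $N\geq D/\varepsilon$ and attach collars of constant volume from Lemma~\ref{lem:collar} at both ends.
\end{proof}

\subsection{Gluing to a Schwarzschild End}
\begin{proposition}[Attaching the End]\label{prop:end}
Suppose we are given an initial collar ending in $(\Sigma,g_-)$ and a monotone cobordism from $(\Sigma,g_-)$ to $(\Sph^n,r_1^2g_*)$, and let $m>\frac12r_1^{n-1}$. Then there is an admissible manifold which agrees with the initial collar near its boundary, is isometric to a Schwarzschild end of mass $m$ outside a compact set, and carries a function as in Lemma~\ref{lem:exclude}.
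\end{proposition}
\begin{proof}
Choose a smooth function $\mu$ on $[r_1,\infty)$ with $\mu(r_1)=\frac12r_1^{n-1}$, $\mu'(r_1)>0$, $0\leq2\mu'(r)<(n-1)r^{n-2}$, and $\mu=m$ for large $r$. Then $p(r)=1-2\mu(r)r^{1-n}$ has a simple zero at $r_1$ and is positive beyond. Let $r(s)$ solve $r''=\frac12p'(r)$ with $r(0)=r_1$ and $r'(0)=0$, so that $r'^2=p(r)$. The metric $ds^2+r(s)^2g_*$ is eventually the Schwarzschild metric of mass $m$, and its scalar curvature is
\begin{align*}
\frac{n(n-1)(1-r'^2)}{r^2}-\frac{2nr''}{r}=\frac{2n\mu'(r)}{r^n}\geq0.
\end{align*}
It is positive at $s=0$. By Lemma~\ref{lem:stop}(2), we can modify $r$ near $s=0$, keeping $\scal>0$ and $r'\geq0$, so that the metric begins with the cylinder $ds^2+r_1^2g_*$.

Glue the three pieces to obtain a connected manifold $(M,\gamma)$ with $\scal(\gamma)\geq0$ and a proper mean convex Morse function $f$. There are levels $0<t_0<t_1<t_2<t_3$ such that $\scal(\gamma)>0$ on $\{t_0\leq f\leq t_3\}$ and $f$ is strictly mean convex on $\{0<f\leq t_1\}$ and on $\{f\geq t_2\}$. Let $\vartheta$ be smooth and supported in $(t_0,t_3)$, with $\vartheta'\geq0$ on $[t_0,t_1]$ and $\vartheta'>0$ on $[t_1,t_2]$. For small $\eta>0$, the metric $e^{2\eta\vartheta(f)}\gamma$ has $\scal\geq0$, and by~\eqref{eq:confH} it makes $f$ strictly mean convex on $\{f>0\}$. It is admissible by Lemma~\ref{lem:exclude}.
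\end{proof}

\section{Main Results}\label{sec:main}
\begin{theorem}[Existence of Extensions]\label{thm:main}
Let $n\geq2$ and $k\geq1$, let $M_1,\dots,M_k$ be admissible manifolds of dimension $n+1$, and let $(\Sigma,g)$ be the disjoint union of their boundaries. For every
\begin{align*}
m>m_o=\frac12\left(\frac{\abs{\Sigma}_g}{\omega_n}\right)^{\frac{n-1}{n}},
\end{align*}
there is an admissible manifold $(M,\gamma)$ with boundary $(\Sigma,g)$ such that
\begin{enumerate}[label=(\roman*)]
\item a neighborhood of $\partial M$ is isometric to a neighborhood of $\Sigma$ in $M_1\sqcup\dots\sqcup M_k$,
\item outside a compact set, $(M,\gamma)$ is isometric to a Schwarzschild end of mass $m$,
\item $M$ carries a function as in Lemma~\ref{lem:exclude}, so $\partial M$ is strictly outward minimizing.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\varepsilon>0$. A large coordinate sphere in $M_j$ is strictly mean convex. After rescaling, its metric is $C^2$-close to $g_*$ and hence isotopic to it. Apply Proposition~\ref{prop:cut} to the region inside this sphere, followed by Lemma~\ref{lem:collar}. We obtain an initial collar which satisfies~(i) and ends in some $(\Sigma,g_-)$ with $\abs{\Sigma}_{g_-}\leq\abs{\Sigma}_g+\varepsilon$. For each $j$, we also obtain a monotone cobordism from $(\partial M_j,g_-)$ to a round sphere. In particular, $\Sigma$ is orientable.

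There is now a monotone cobordism from $(\Sigma,g_-)$ to finitely many round spheres of total volume at most $\abs{\Sigma}_g+2\varepsilon$. For $n\geq3$, this follows by applying Proposition~\ref{prop:tube} to each $\partial M_j$. For $n=2$, each component of $(\Sigma,g_-)$ is orientable with positive curvature, so it is a sphere. Lemmas~\ref{lem:iso}(2) and~\ref{lem:collar} connect it to the round sphere of the same area.

Merge these round spheres two at a time by Proposition~\ref{prop:merge}, using product cobordisms for the others. We arrive at one round sphere of volume at most $\abs{\Sigma}_g+3\varepsilon$. If $\varepsilon$ is small, its radius $r_1$ satisfies $\frac12r_1^{n-1}<m$, and Proposition~\ref{prop:end} completes the proof.
\end{proof}

\begin{corollary}[Horizons in Three Dimensions]\label{cor:three}
A closed Riemannian surface $(\Sigma,g)$ is the boundary of an admissible manifold if and only if each of its components is a sphere with $\lambda_1(-\triangle_g+K(g))\geq0$. In this case, every mass $m>\sqrt{\abs{\Sigma}_g/16\pi}$ occurs.
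\end{corollary}
\begin{proof}
The necessity is well known. It also follows from the above: the components are spheres, and $g$ is a limit of the metrics $g_{\tau_h}\in\Mp$ in the proof of Proposition~\ref{prop:cut}. Conversely, a single sphere bounds an admissible manifold if $\lambda_1>0$ by~\cite{MS} and if $\lambda_1=0$ by~\cite{CM}. Apply Theorem~\ref{thm:main} to these manifolds.
\end{proof}

The manifolds in Theorem~\ref{thm:main} contain matter. It can be traded for high frequency gravitational waves, an idea familiar from the work of Burnett~\cite{Burnett} and, for scalar curvature, of Lohkamp~\cite{Lohkamp}. For a connected horizon in three dimensions, vacuum extensions were found by Miao and Xie~\cite{MX} by another method.

\begin{theorem}[Sharpness in Vacuum]\label{thm:vacuum}
Let $n\geq2$ and $A_1,\dots,A_k,\varepsilon>0$. There is a scalar-flat admissible manifold with $k$ boundary components, the $i$-th of which is $\varepsilon$-close in $C^2$ to the round $n$-sphere of volume $A_i$, whose mass is less than $\frac12\left((A_1+\dots+A_k)/\omega_n\right)^{(n-1)/n}+\varepsilon$.
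\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} with $m=m_o+\varepsilon/2$ to Schwarzschild exteriors with horizon volumes $A_i$, and call the result $(M,\gamma,f)$. Then $\scal(\gamma)$ has compact support in the interior. Near $\partial M$, the level sets of $f$ are the Schwarzschild coordinate spheres, so they have $H\geq c\dist(\cdot,\partial M)$.

Fix $q>n+1$. Choose finitely many disjoint flow boxes of $f$ in $\{\scal(\gamma)>0,\ df\neq0\}$ and a cut-off function $\xi$ supported in them, such that $V=(1-\xi^2)\scal(\gamma)\geq0$ is as small in $L^q$ as we wish. In each box, write $\gamma=v^2dt^2+\sum_j(e^j)^2$ with $t=f$ and an orthonormal coframe $e^j$ of the leaves. Define $\gamma_N$ by replacing $(e^1)^2+(e^2)^2$ with
\begin{align*}
e^{2b}(e^1)^2+e^{-2b}(e^2)^2,\qquad b=N^{-1}v\,\xi\sqrt{\scal(\gamma)}\,\sin(Nt).
\end{align*}
This changes neither $\abs{\nabla f}$ nor the volume form of the leaves, so $H$ is unchanged. By~\eqref{eq:scal},
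\begin{align*}
\scal(\gamma_N)=\scal(\gamma)\left(1-2\xi^2\cos^2(Nt)\right)-2\xi\sqrt{\scal(\gamma)}\,(\II_{11}-\II_{22})\cos(Nt)+O(1/N).
\end{align*}
As $N\to\infty$, the metrics $\gamma_N$ are uniformly Lipschitz and converge uniformly to $\gamma$, while $\scal(\gamma_N)$ is bounded and converges weakly to $V$.

By Rellich's Theorem, the quadratic forms of $-\frac{4n}{n-1}\triangle_{\gamma_N}+\scal(\gamma_N)$ converge to that of $-\frac{4n}{n-1}\triangle_\gamma+V$, uniformly on compactly supported functions of unit Dirichlet energy. So they are coercive for large $N$. Let $u_N$ and $u$ be the solutions of the corresponding homogeneous equations which tend to $1$ at infinity and satisfy the Neumann condition on $\partial M$. Then $u_N\to u$ in energy. The $W^{2,q}$-estimates are uniform in $N$, so $u_N\to u$ in $C^1$ on compact sets. Outside the support of $\scal(\gamma)$, these functions are $\gamma$-harmonic. Hence the convergence is smooth near $\partial M$ and holds with the weight $r^{1-n}$ on the end. In the same sense, $u\to1$ as $\Vert V\Vert_{L^q}\to0$.

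For small $V$ and then large $N$, the metric $u_N^{4/(n-1)}\gamma_N$ is therefore scalar-flat with minimal boundary, and its mass and boundary metric are close to those of $\gamma$. By~\eqref{eq:confH}, $f$ is still strictly mean convex on $\{f>0\}$. Near $\partial M$, this uses the Neumann condition, which makes the error term a small multiple of $\dist(\cdot,\partial M)$. Lemma~\ref{lem:exclude} gives admissibility.
\end{proof}

\begin{remark}[Instability]
Lee and Sormani~\cite{LS} observed that almost equality in~\eqref{eq:RPI} allows long necks, and the extensions in~\cite{MS,CCGP} show that it does not force the horizon to be nearly round. Theorems~\ref{thm:main} and~\ref{thm:vacuum} show that it gives no information on the number of black holes or their relative sizes either, even in vacuum. For a positive stability result in dimension three, see Dong~\cite{Dong}.
\end{remark}

\section{Application to the Bartnik Mass}\label{sec:Bartnik}
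For a closed Riemannian $n$-manifold $(\Sigma,g)$, let $\mathcal{A}(\Sigma,g)$ be the class of admissible manifolds with boundary isometric to $(\Sigma,g)$, and let
\begin{align*}
\mathcal{B}(\Sigma,g):=\inf\left\{m_{\mathrm{ADM}}(M,\gamma)\;\middle\vert\;(M,\gamma)\in\mathcal{A}(\Sigma,g)\right\},
\end{align*}
with $\inf\emptyset=\infty$. The boundary of an admissible manifold is outward minimizing, since otherwise its minimizing enclosure would contain a further minimal hypersurface. The Riemannian Penrose Inequality states that~\eqref{eq:RPI} holds for complete asymptotically Euclidean manifolds with $\scal\geq0$ and outward minimizing minimal boundary, see \cite{Bray} for $n=2$, \cite{BL} for $n\leq6$, and the preprint~\cite{BZ} for all $n$. It is used only for the lower bound in the following theorem.

\begin{theorem}[Bartnik Mass of Apparent Horizons]\label{thm:Bartnik}
Let $n\geq2$. If $\mathcal{A}(\Sigma,g)\neq\emptyset$, then
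\begin{align*}
\mathcal{B}(\Sigma,g)=\frac12\left(\frac{\abs{\Sigma}_g}{\omega_n}\right)^{\frac{n-1}{n}}.
\end{align*}
The condition $\mathcal{A}(\Sigma,g)\neq\emptyset$ is preserved under finite disjoint unions. For $n=2$, it holds if and only if every component of $\Sigma$ is a sphere with $\lambda_1(-\triangle_g+K(g))\geq0$.
\end{theorem}
\begin{proof}
The lower bound is~\eqref{eq:RPI}. The upper bound and the claim on unions follow from Theorem~\ref{thm:main}. The last claim is Corollary~\ref{cor:three}.
\end{proof}

For instance, the formula holds for any finite union of the spheres for which asymptotically Euclidean extensions are constructed in~\cite{CPM,CCGP,LM}.

\begin{remark}[Cosmological Constant and Charge]
Let $\Lambda<0$. In Proposition~\ref{prop:end}, one may instead take $p(r)=1-2\mu(r)r^{1-n}-\frac{2\Lambda r^2}{n(n+1)}$, with $\mu(r_1)$ determined by $p(r_1)=0$. The end then has $\scal=2\Lambda+2n\mu'r^{-n}$, and the proof goes through with $\scal-2\Lambda$ in place of $\scal$. Write $\abs{\Sigma}_g=\omega_nr_o^n$. We conclude that the horizons in Theorem~\ref{thm:main} also have extensions with $\scal\geq2\Lambda$, properties (i) and (iii), and an anti-de~Sitter--Schwarzschild end of any mass
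\begin{align*}
m>\frac{r_o^{n-1}}{2}\left(1-\frac{2\Lambda r_o^2}{n(n+1)}\right).
\end{align*}
This extends the uncharged case of the generalized Bartnik mass estimate of~\cite{CCGP} to these horizons. We have not treated electric charge. In particular, we do not know whether two charged horizons in three dimensions can merge with arbitrarily small gain of area.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bartnik} R.~Bartnik, \emph{New definition of quasilocal mass}, Phys. Rev. Lett. \textbf{62} (1989), 2346--2348.
\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.
\bibitem{Bray} H.~L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.
\bibitem{BL} H.~L. Bray and D.~A. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009), 81--106.
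\bibitem{Brill} D.~R. Brill, \emph{On the positive definite mass of the Bondi--Weber--Wheeler time-symmetric gravitational waves}, Ann. Physics \textbf{7} (1959), 466--483.
\bibitem{Burnett} G.~A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. \textbf{30} (1989), 90--96.
\bibitem{CCGP} A.~J. Cabrera~Pacheco, C.~Cederbaum, P.~Gehring, and A.~Pe\~nuela~Diaz, \emph{Constructing electrically charged Riemannian manifolds with minimal boundary, prescribed asymptotics, and controlled mass}, J. Geom. Phys. \textbf{185} (2023), 104746.
\bibitem{CPM} A.~J. Cabrera~Pacheco and P.~Miao, \emph{Higher dimensional black hole initial data with prescribed boundary metric}, Math. Res. Lett. \textbf{25} (2018), 937--956.
\bibitem{CM} A.~Chau and A.~Martens, \emph{Exterior Schwarzschild initial data for degenerate apparent horizons}, arXiv preprint (2020).
\bibitem{Dong} C.~Dong, \emph{Stability for the 3D Riemannian Penrose inequality}, Geom. Topol. \textbf{29} (2025), 4911--4945.
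\bibitem{Galloway} G.~J. Galloway, \emph{Rigidity of marginally trapped surfaces and the topology of black holes}, Comm. Anal. Geom. \textbf{16} (2008), 217--229.
\bibitem{Gromov} M.~Gromov, \emph{Plateau--Stein manifolds}, Cent. Eur. J. Math. \textbf{12} (2014), 923--951.
\bibitem{GL} M.~Gromov and H.~B. Lawson, Jr., \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.
\bibitem{HL} F.~R. Harvey and H.~B. Lawson, Jr., \emph{Geometric plurisubharmonicity and convexity: an introduction}, Adv. Math. \textbf{230} (2012), 2428--2456.
\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.
\bibitem{Ilmanen} T.~Ilmanen, \emph{The level-set flow on a manifold}, Proc. Sympos. Pure Math. \textbf{54}, Part~1, Amer. Math. Soc., 1993, 193--204.
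\bibitem{LS} D.~A. Lee and C.~Sormani, \emph{Near-equality of the Penrose inequality for rotationally symmetric Riemannian manifolds}, Ann. Henri Poincar\'e \textbf{13} (2012), 1537--1556.
\bibitem{LM} C.~Li and C.~Mantoulidis, \emph{Metrics with $\lambda_1(-\Delta+kR)\geq0$ and flexibility in the Riemannian Penrose inequality}, Comm. Math. Phys. \textbf{401} (2023); arXiv:2106.15709.
\bibitem{Lohkamp} J.~Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. \textbf{313} (1999), 385--407.
\bibitem{MS} C.~Mantoulidis and R.~Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity \textbf{32} (2015), 205002.
\bibitem{MX} P.~Miao and N.~Xie, \emph{Bartnik mass via vacuum extensions}, Internat. J. Math. \textbf{30} (2019).
\bibitem{SY} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.
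\bibitem{SW} B.~Solomon and B.~White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. \textbf{38} (1989), 683--691.
\bibitem{White} B.~White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000), 665--695.
\bibitem{WhiteMP} B.~White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. \textbf{18} (2010), 421--432.
\bibitem{Witten} E.~Witten, \emph{Instability of the Kaluza--Klein vacuum}, Nuclear Phys. B \textbf{195} (1982), 481--492.
\end{thebibliography}
\end{document}
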